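\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ques}[lemma]{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ra}{\rightarrow}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\nrd}{\operatorname{nrd}}
\newenvironment{pf}{\par\noindent Proof:}{\qed\par\medskip}

\title{Abelian points on curves of large systole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K^{\ab}$ be the maximal abelian extension of a function field $K$ of
characteristic zero. We show: (i) a complex curve of hyperbolic systole greater
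than $27$, for instance a Shimura curve of level at least $855$, is not
dominated by any abelian cover of $\PP^1$; (ii) over any complex function field
in one variable, the abelian points of such a curve have explicitly bounded
height; and (iii) $K^{\ab}$ is never a large field. In particular some curve
over $\Q(t)$ has a finite, nonempty set of $\Q(t)^{\ab}$-points. An appendix
deduces that abelian quotients of powers of the curves in (i) are Kobayashi
hyperbolic.
\end{abstract}

\maketitle

\noindent Convention: Curves are smooth, projective and geometrically connected.
Hyperbolic metrics have curvature $-1$. An \emph{abelian cover} of a Riemann
surface $Z$ is a quotient map $p: Y \ra Y/G = Z$, where $G$ is a finite abelian
group acting on a Riemann surface $Y$, freely outside a discrete set. Thus
ramification is allowed.

\section{Introduction}

\noindent In \cite{Zariski}, O. Zariski proved that a general curve of genus
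greater than $6$ has no map to $\PP^1$ with solvable monodromy, and asked whether
it might nevertheless be \emph{dominated} by a curve which has one. In other
words, must every complex curve have a nonconstant point over the solvable
closure of $\C(t)$? He thought not. Pirola and Schlesinger \cite{PS} showed that
domination really is the weaker condition.

There is a related problem in field arithmetic. Following Pop \cite{Pop}, a field
$L$ is \emph{large} (or \emph{ample}) if every curve over $L$ with one
$L$-rational point has infinitely many. Whether $\Q^{\ab}$ is large is the first
question of the survey \cite{BF}; a positive answer would imply Shafarevich's
conjecture on its absolute Galois group. One may ask the same about $K^{\ab}$ for
a function field $K$.

The two problems have a difficulty in common. A cover of $\PP^1$ of degree $n$
dominates only curves of gonality at most $n$, so any one Galois group is easily
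excluded. But a single curve must exclude infinitely many groups, each with
arbitrary ramification. The closest work that we know of, by Rawson \cite{Rawson}
and Dolorfino \cite{Dolorfino}, keeps the group or the degree fixed.

\medskip\noindent
We settle the abelian case of the first problem, with explicit curves defined
over number fields, and the second problem for all function fields of
characteristic zero. For a complex curve $C$ of genus at least $2$, the
\emph{systole} $\sys(C)$ is the length of the shortest closed geodesic in its
hyperbolic metric.

\begin{thm}
\label{PLANE} Suppose $\sys(C) > 27$. If $Y$ is a connected abelian cover of
$\PP^1$, of an elliptic curve or of $\C$, then every holomorphic map $Y \ra C$ is
constant. In particular $C(\C(t)^{\ab}) = C(\C)$.
\end{thm}

\noindent So such a curve has no parametrization, even many-to-one, by rational
expressions in $t$ and in roots of polynomials in $t$. Examples are easy to write
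down.

\begin{cor}
\label{SHIMURA} Let $\mathcal O$ be a maximal order in an indefinite quaternion
division algebra over $\Q$, and let $\Gamma(N)$ be the group of elements of
$1 + N\mathcal O$ of reduced norm $1$. For $N \geq 855$, the Shimura curve
uniformized by $\Gamma(N)$ is not dominated by any abelian cover of $\PP^1$.
\end{cor}

\begin{pf}
We use the trace estimate of Buser and Sarnak \cite{BS}. If
$\gamma = 1 + Nx \neq 1$ has reduced norm $1$, then $\trd x = -N \nrd x$, so
$\trd \gamma = 2 - N^2 \nrd x$. Since $\nrd x$ is a nonzero integer,
$|\trd \gamma| \geq N^2 - 2 > 2\cosh(27/2)$. Hence $\gamma$ is hyperbolic, of
translation length greater than $27$, and Theorem \ref{PLANE} applies.
\end{pf}

\noindent Over an arbitrary function field $K = \C(Z)$ there may well be
nonconstant points, since $Z$ may dominate $C$. A point $P \in C(\overline K)$ is
given by a finite cover $p: Y \ra Z$ and a map $f: Y \ra C$, and its height is
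\[ h(P) = (2g(C)-2) \, \frac{\deg f}{\deg p}. \]
For nonconstant $P$, the Riemann--Hurwitz formula gives
$h(P) \leq 2g(Z) - 2 + \deg R_p/\deg p$, where $R_p$ is the ramification divisor
of $p$. This is Vojta's height inequality \cite{Vojta} for a constant curve. The
last term is unbounded as $p$ runs through the abelian covers of $Z$. We show
that, at a small cost, it can be dropped.

\begin{thm}
\label{HEIGHT} Suppose $\sys(C) > 27$, and let $K = \C(Z)$ with $g(Z) \geq 2$.
Then every $P \in C(K^{\ab})$ satisfies
\[ h(P) \leq \left( 1 + \Big( \frac{16 \pi}{\sys(C) - 27} \Big)^2 \right)
(2g(Z)-2). \]
\end{thm}

\noindent The identity map of $Z = C$ shows that the coefficient cannot be less
than $1$. Our answer to the question on large fields is the following.

\begin{thm}
\label{LARGE} Let $K$ be a finitely generated transcendental extension of a field
of characteristic zero. There are an element $t \in K$ and a curve $X_{/\Q(t)}$
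such that $X(\Q(t)) \neq \emptyset$ and $X(K^{\ab})$ is finite. Neither $K^{\ab}$
nor any of its finite extensions is large.
\end{thm}

\noindent This includes $K = \Q(t)$ and $K = \overline{\Q}(t)$, whose constant
fields leave no room for a curve with very general moduli.

\medskip\noindent
The proofs have a local and a global step. In $\S 2$ we prove a Schwarz lemma for
abelian covers of the disc. It bounds the effect of one inertia generator on a
bounded holomorphic function, however many other branch points there are. It
follows that if $f$ lifts to the universal cover of $C$ over all discs of one
radius, then it does so over all discs of a slightly larger radius: the
obstructions are commutators, and they are too short to be nontrivial in
$\pi_1(C)$. So $f$ lifts over discs whose size depends only on $\sys(C)$. In
$\S 3$ we deduce the theorems.

Two ingredients of the Schwarz lemma are known in other settings. Applying the
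maximum principle to the displacement of a central deck transformation is Lin's
method for proving Liouville theorems on nilpotent covers \cite{Lin},
\cite{LZ}. Reading Pick's inequality as a bound on the norm of a matrix goes back
to Sarason \cite{Sarason}. The use of short commutators is in the spirit of the
Zassenhaus--Margulis lemma.

We do not answer Zariski's question for all solvable covers, nor do we decide
whether $\Q^{\ab}$ is large. The limits of the method are discussed in $\S 4$. In
an appendix we give an application to hyperbolic varieties, with a conditional
consequence over number fields.

\section{Covers of the disc}

\noindent Let $\Delta$ be the unit disc and $d$ its hyperbolic distance, so that
\begin{equation}
\label{DIST}
\cosh^2 \frac{d(u,v)}{2} = \frac{|1-u\overline v|^2}{(1-|u|^2)(1-|v|^2)}, \qquad
\sinh^2 \frac{d(u,v)}{2} = \frac{|u-v|^2}{(1-|u|^2)(1-|v|^2)}.
\end{equation}
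A \emph{disc of radius $r$} will be an open ball for $d$. The one centered at $0$
is $\{|z| < \tanh(r/2)\}$. In this section covers need not be connected.

Let $p: Y \ra Z$ be an abelian cover with group $G$, and let $a \in Z$ be a
branch point. The stabilizer of a point over $a$ is cyclic, say of order $n_a$,
and has a unique generator $\sigma_a$ whose derivative at that point is
$\zeta = e^{2\pi i/n_a}$. Because $G$ is abelian, $\sigma_a$ is the same for all
points over $a$. Thus if $z$ is a local coordinate vanishing at $a$, then at
\emph{every} point of $p^{-1}(a)$ there is a local coordinate $w$ with
\begin{equation}
\label{COORD} w^{n_a} = z \circ p, \qquad w \circ \sigma_a = \zeta w.
\end{equation}
Everything rests on the following estimate.

\begin{lemma}
\label{SCHWARZ} Let $p: Y \ra \Delta$ be an abelian cover branched at $0$ (and
perhaps elsewhere), put $\sigma = \sigma_0$, and let $F: Y \ra \Delta$ be
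holomorphic. If $p(y) \neq 0$, then
\[ \sinh \frac{d(F(y), F(\sigma y))}{2} \leq \frac{\pi}{\log(1/|p(y)|)}. \]
\end{lemma}

\begin{pf}
Let $n$ be the order of $\sigma$ and $\zeta = e^{2\pi i/n}$. For $k \in \Z/n\Z$
put
\[ F_k = \frac 1n \sum_{m=0}^{n-1} \zeta^{-mk} F \circ \sigma^m, \]
so that $F_k \circ \sigma = \zeta^k F_k$ and
$F \circ \sigma^m = \sum_k \zeta^{mk} F_k$. The circulant matrix
$A(y) = (F_{j-k}(y))_{0 \leq j,k < n}$ is normal, with eigenvalues
$F(\sigma^m y)$. Hence its operator norm is less than $1$.

Given $y$ with $p(y) \neq 0$, choose $t$ with $t^n = p(y)$, and let $D_t$ be the
diagonal matrix with entries $1, t, \ldots, t^{n-1}$. Put
\[ M = D_t^{-1} A(y) D_t = \big( F_{j-k}(y) \, t^{k-j} \big)_{0 \leq j,k < n},
\qquad \nu(y) = \|M\|. \]
Another choice of $t$ conjugates $M$ by a unitary matrix, so $\nu$ is well
defined. Locally $t$ can be chosen to be holomorphic in $y$. Near a point over
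$0$ we take for $t$ the coordinate $w$ of (\ref{COORD}). Only powers $w^i$ with
$i \equiv j-k \pmod n$ occur in the Taylor series of $F_{j-k}$, so for $j \geq k$
this function vanishes to order at least $j-k$. Thus the entries of $M$ remain
holomorphic at $w = 0$. Being locally the norm of a holomorphic matrix, $\nu$
extends to a continuous subharmonic function on all of $Y$.

Now $\nu(y) \leq \|D_t^{-1}\| \, \|D_t\| \leq 1/|p(y)|$. For $0 < R < 1$ the set
$\{|p| \leq R\}$ is compact, and the maximum principle gives $\nu \leq 1/R$ on
it. Letting $R \ra 1$, we find that $\nu \leq 1$ on $Y$.

Fix $y$ and $t$. For $m = 0, 1$ put $t_m = \zeta^m t$ and $u_m = F(\sigma^m y)$,
and let $x_m \in \C^n$ be the vector $(t_m^{\,n-1-k})_{0 \leq k < n}$. Then
\[ (M x_m)_j = t_m^{\,n-1-j} \sum_k \zeta^{m(j-k)} F_{j-k}(y) = u_m (x_m)_j . \]
Since $\|M\| \leq 1$, the Hermitian form
$H(x,x') = \langle x,x' \rangle - \langle Mx, Mx' \rangle$ is positive
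semidefinite. Summing a geometric series, we have
\[ H(x_l, x_m) = (1 - |t|^{2n}) \,
\frac{1 - u_l \overline{u_m}}{1 - t_l \overline{t_m}} . \]
By (\ref{DIST}), the inequality $|H(x_0,x_1)|^2 \leq H(x_0,x_0) H(x_1,x_1)$ says
exactly that $d(u_0,u_1) \leq d(t, \zeta t)$. Finally, with
$L = \log(1/|p(y)|)$,
\[ \sinh \frac{d(t,\zeta t)}{2} = \frac{|t| \, |1-\zeta|}{1-|t|^2}
= \frac{\sin(\pi/n)}{\sinh(L/n)} \leq \frac{\pi}{L}, \]
as required.
\end{pf}

\noindent We shall apply this on a disc centered halfway between the branch point
and the point of interest.

\begin{lemma}
\label{MIDPOINT} For each $r > 0$ there is a number $\ell(r)$, with
$r < \ell(r) < 2r$, having the following property. Let $p: Y \ra \Delta$ be an
abelian cover, $a$ a branch point, and $z \in \Delta$ a point with
$d(a,z) \leq \ell(r)$. Let $U$ be the disc of radius $r$ centered at the midpoint
of $a$ and $z$. Then for every holomorphic $F: p^{-1}(U) \ra \Delta$ and every
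$y \in p^{-1}(z)$,
\[ d(F(y), F(\sigma_a y)) < 2r + 6.7. \]
\end{lemma}

\begin{pf}
The case $z = a$ is trivial, so suppose $0 < \ell = d(a,z) < 2r$. Move the
midpoint to $0$, rotate, and dilate $U$ onto $\Delta$. The points $a$ and $z$
become $\pm b$, where $b = \tanh(\ell/4)/\tanh(r/2)$. An automorphism of $\Delta$
taking the first to $0$ takes the second to a point of modulus
$\tau = 2b/(1+b^2)$, and
\[ \log \frac 1\tau \geq 2 \, \frac{1-\tau}{1+\tau}
= 2 \Big( \frac{1-b}{1+b} \Big)^2 . \]
So Lemma \ref{SCHWARZ} gives
\[ \sinh \frac{d(F(y),F(\sigma_a y))}{2} \leq
\frac{\pi}{2} \Big( \frac{1+b}{1-b} \Big)^2 . \]
The right side is continuous and increasing in $\ell$. At $\ell = r$ we have
$b = (1 + \tanh^2(r/4))/2$, and its value is
\[ \frac{\pi}{2} \big( 1 + 2\cosh(r/2) \big)^2 \leq \frac{9\pi}{2} e^r
< e^r \sinh 3.35 \leq \sinh(r + 3.35), \]
because $9\pi/2 < 14.2 < \sinh 3.35$. The strict inequality persists for $\ell$
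slightly larger than $r$.
\end{pf}

\noindent Now let $C = \Gamma \backslash \Delta$ be a curve of genus at least
$2$. The group $\Gamma$ is torsion-free, and each of its nontrivial elements
moves each point of $\Delta$ by at least $\sys(C)$. Given $p: Y \ra Z$ and a
holomorphic map $f: Y \ra C$, say that $f$ \emph{lifts over} an open set
$U \subset Z$ if its restriction to $p^{-1}(U)$ lifts to a holomorphic map to
$\Delta$. Equivalently, $f$ takes every loop in $p^{-1}(U)$ to a null-homotopic
loop in $C$.

For a path $\alpha$ in $Y$, define its \emph{displacement} to be the distance
between the endpoints of any lift of $f \circ \alpha$ to $\Delta$. Displacement
is unchanged by reversing a path and is subadditive under concatenation. A loop
of displacement less than $\sys(C)$ has null-homotopic image in $C$.

\begin{prop}
\label{LIFT} Suppose $\sys(C) \geq 27 + 8\rho$ with $\rho > 0$. Let
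$p: Y \ra \Delta$ be an abelian cover such that the distances between its
distinct branch points are bounded away from zero. Then every holomorphic map
$f: Y \ra C$ lifts over every disc of radius $\rho$.
\end{prop}

\begin{pf}
Let $S$ be the set of branch points. A sufficiently small disc contains at most
one point of $S$, and its preimage is then a disjoint union of discs. So the
supremum $r$ of those $r' \leq \rho$ such that $f$ lifts over all discs of radius
$r'$ is positive. Since loops are compact, $f$ lifts over all discs of radius $r$
itself. Suppose $r < \rho$, and let $B$ be any disc of radius
$r' = \min(\rho, \ell(r)) > r$. We will show that $f$ lifts over $B$, which
contradicts the definition of $r$.

The set $S \cap B$ is finite. Choose $z \in B \setminus S$ so close to the center
that $d(z,a) < r'$ for all $a \in S \cap B$, and lying on no geodesic through two
points of $S \cap B$. For $a \in S \cap B$, let $\gamma_a$ be the loop which
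follows the geodesic from $z$ almost to $a$, goes once counterclockwise around a
small circle about $a$, and returns along the same geodesic. These loops generate
$\Pi = \pi_1(B \setminus S, z)$.

Taking the circle small enough, $\gamma_a$ lies in the disc $U_a$ of radius $r$
centered at the midpoint of $z$ and $a$. Over $U_a$ the map $f$ has a lift $F$.
By (\ref{COORD}), and because $\sigma_a$ commutes with path lifting, the lift of
$\gamma_a$ to $Y$ which starts at $y \in p^{-1}(z)$ ends at $\sigma_a y$. Its
displacement is therefore $d(F(y), F(\sigma_a y))$, which is less than $2r + 6.7$
by Lemma \ref{MIDPOINT}. Note that this holds for every $y \in p^{-1}(z)$.

Let $N \subset \Pi$ consist of the classes all of whose lifts to $Y$ are loops
with null-homotopic image in $C$. This is a normal subgroup. It contains
$\gamma_a^{n_a}$, whose lifts are already contractible in $Y$. It also contains
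each commutator $[\gamma_a, \gamma_{a'}]$: the lifts are loops because $G$ is
abelian, and their displacement is less than
\[ 4(2r + 6.7) < 8\rho + 27 \leq \sys(C). \]
Hence $\Pi/N$ is finite.

Any loop $\alpha$ in $p^{-1}(B)$ is freely homotopic to a closed lift of some
$\gamma \in \Pi$. A positive power of $\gamma$ lies in $N$, so $f \circ \alpha$
has finite order in $\Gamma$. Since $\Gamma$ is torsion-free, $f \circ \alpha$ is
null-homotopic. Thus $f$ lifts over $B$.
\end{pf}

\noindent Remark: The spacing of the branch points serves only to start the
argument. The radius $\rho$ depends neither on it nor on $G$.

\section{Function fields}

\subsection{Bases of genus zero and one}
We prove Theorem \ref{PLANE}. By removing the fiber over $\infty \in \PP^1$, or
by pulling back to the universal cover of an elliptic curve, it suffices to treat
a possibly disconnected abelian cover $p: Y \ra \C$ and to show that
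$f: Y \ra C$ is locally constant.

Put $\rho = (\sys(C) - 27)/8$. The region $\{|z| < R\}$ is isomorphic to $\Delta$
and contains finitely many branch points. By Proposition \ref{LIFT}, $f$ lifts
over $\{|z| < R \tanh(\rho/2)\}$. As $R$ is arbitrary, $f$ lifts to a map
$F: Y \ra \Delta$. The elementary symmetric functions of the $F \circ \sigma$,
$\sigma \in G$, are bounded entire functions, hence constant. So $F$ takes only
finitely many values. \qed

\subsection{The height bound}
We prove Theorem \ref{HEIGHT}. Let $P$ be given by a connected abelian cover
$p: Y \ra Z$ with group $G$ and a map $f: Y \ra C$. Write $\omega_C$, $\omega_Z$
for the hyperbolic area forms, and define a function $\mu \geq 0$ on $Z$, away
from the branch points, by $p_* f^* \omega_C = \mu \, \omega_Z$. By
Gauss--Bonnet,
\begin{equation}
\label{AREA} \int_Z \mu \, \omega_Z = 2\pi |G| \, h(P), \qquad
\int_Z \omega_Z = 2\pi (2g(Z) - 2).
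\end{equation}
Pull everything back to the universal cover $\Delta$ of $Z$, keeping the same
notation. The branch points form finitely many orbits of a cocompact discrete
group, so Proposition \ref{LIFT} applies, with $\rho = (\sys(C)-27)/8$.

We use the bounded primitive of the hyperbolic area form, as in \cite{Gromov}.
Let $B$ be the disc of radius $\rho$ centered at $c \in \Delta$. Over $B$, lift
$f$ to a map $F$ into the upper half plane $\{x + iy : y > 0\}$, and put
$\theta = F^*(dx/y)$. Since $F$ is holomorphic,
\[ d\theta = \theta \wedge *\theta = f^* \omega_C . \]
Let $\Phi \neq 0$ be a smooth real function with compact support in $(0,\rho)$,
and put $\varphi(z) = \Phi(d(c,z))$ and $\psi = \varphi \circ p$. By Stokes'
theorem and Cauchy--Schwarz on $p^{-1}(B)$,
\[ \int \psi^2 f^*\omega_C = -2 \int d\psi \wedge \psi\theta \leq
2 \Big( \int d\psi \wedge *d\psi \Big)^{1/2}
\Big( \int \psi^2 f^*\omega_C \Big)^{1/2} . \]
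The Dirichlet integral is conformally invariant, so this gives
\[ \int_{\Delta} \Phi(d(c,z))^2 \, \mu(z) \, \omega_Z(z) \leq
4|G| \int_\Delta d\varphi \wedge *d\varphi
= 8\pi |G| \int_0^\rho \Phi'(r)^2 \sinh r \, dr . \]
Integrate over $c$ in a fundamental domain for $Z$. Since $\mu$ is invariant
under $\pi_1(Z)$, the left side unfolds to
$2\pi \int_0^\rho \Phi(r)^2 \sinh r \, dr \cdot \int_Z \mu \, \omega_Z$. By
(\ref{AREA}),
\begin{equation}
\label{RAYLEIGH} h(P) \leq 4 \, (2g(Z)-2) \,
\frac{\int_0^\rho \Phi'(r)^2 \sinh r \, dr}{\int_0^\rho \Phi(r)^2 \sinh r \, dr}.
\end{equation}
Write $\Phi = v/\sqrt{\sinh r}$. The denominator becomes $\int v^2$, and after an
integration by parts the numerator becomes
\[ \int_0^\rho \Big( v'^2 + \Big( \frac 14 - \frac{1}{4\sinh^2 r} \Big) v^2 \Big)
dr \leq \int_0^\rho \Big( v'^2 + \frac{v^2}{4} \Big) dr . \]
The infimum of $\int v'^2 / \int v^2$ over smooth $v \neq 0$ compactly supported
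in $(0,\rho)$ is $\pi^2/\rho^2$. So (\ref{RAYLEIGH}) yields
$h(P) \leq (1 + 4\pi^2/\rho^2)(2g(Z)-2)$, which is the assertion. \qed

\subsection{Curves with only constant points}
If $C$ may be chosen after $Z$, there are no nonconstant abelian points at all.
We give a condition in terms of the hyperbolic diameter of $Z$.

\begin{thm}
\label{DIAM} Let $K = \C(Z)$ with $g(Z) \geq 2$. If
$\sys(C) \geq 27 + 8 \diam(Z)$, then $C(K^{\ab}) = C(\C)$.
\end{thm}

\begin{pf}
Put $\delta = \diam(Z)$. Let $p: Y \ra Z$ be a connected abelian cover and
$f: Y \ra C$ a holomorphic map. We first remove the ramification.

Let $a \in Z$ be a branch point and let $y \in Y$. The points $a$ and $p(y)$ have
lifts to the universal cover of $Z$ at distance at most $\delta$. By Proposition
\ref{LIFT} and Lemma \ref{MIDPOINT}, with $\rho = r = \delta$, the distance in
$C$ from $f(y)$ to $f(\sigma_a y)$ is less than $2\delta + 6.7$. This is less
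than the injectivity radius $\sys(C)/2$, so $f$ and $f \circ \sigma_a$ are
homotopic along shortest geodesics. Holomorphic $1$-forms on $Y$ are determined
by their cohomology classes, so the composites of these two maps with an
Abel--Jacobi embedding of $C$ have the same differential. They also agree at a
fixed point of $\sigma_a$. Hence $f = f \circ \sigma_a$. Dividing $Y$ by the
subgroup generated by all the $\sigma_a$, we may assume that $p$ is unramified.

Now $p$ is a local isometry, and $f$ does not increase lengths by the
Schwarz--Pick lemma. The group $\pi_1(Z)$ is generated by loops of length less
than $2\delta + 1$: cut any loop into arcs of length less than $1$ and join the
cut points to the base point by shortest paths. Every lift to $Y$ of a commutator
of two such generators is a loop of length less than $8\delta + 4 < \sys(C)$, so
its image in $C$ is null-homotopic. The conjugates of these commutators generate
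the commutator subgroup of $\pi_1(Z)$, which is therefore killed by $f_*$. Thus
$f_* \pi_1(Y)$ is abelian, and so of infinite index in $\pi_1(C)$. Then $f$ lifts
to a noncompact cover of $C$. Since $Y$ is compact, $f$ is constant.
\end{pf}

\subsection{The proof of Theorem \ref{LARGE}}
We need curves of large systole over $\Q$. The construction is standard.

\begin{lemma}
\label{OVERQ} For every $s$ there is a curve $C_{/\Q}$ of genus at least $2$ with
$C(\Q) \neq \emptyset$ and $\sys(C_{/\C}) \geq s$.
\end{lemma}

\begin{pf}
Take a genus $2$ curve $C_0$ over $\Q$ with a rational point, and let $\Gamma$ be
the fundamental group of $C_0(\C)$. The intersection $\Gamma_m$ of its subgroups
of index at most $m$ is normal and of finite index. Only finitely many conjugacy
classes of $\Gamma$ have translation length less than $s$, and $\Gamma$ is
residually finite, so for large $m$ the group $\Gamma_m$ misses all the
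nontrivial ones. The rational point identifies the \'etale fundamental group of
$C_0$ with $\widehat\Gamma \rtimes \Gal(\overline\Q/\Q)$. The closure
$\widehat\Gamma_m$ is characteristic in $\widehat\Gamma$, so
$\widehat\Gamma_m \rtimes \Gal(\overline\Q/\Q)$ is an open subgroup. The
corresponding cover $C$ of $C_0$ is geometrically connected, has a rational
point, and is uniformized by $\Gamma_m$.
\end{pf}

\noindent Let $K$ be as in Theorem \ref{LARGE}, with transcendence basis
$t_1, \ldots, t_n$ over its field of constants $k$, and put $t = t_n$. Replacing
$K$ by an algebraic extension only enlarges $K^{\ab}$. So we may replace $k$ by
the algebraic closure of $k(t_1, \ldots, t_{n-1})$, and assume that $K = k(Z)$
for a curve $Z_{/k}$ of genus at least $2$. Note that $t \notin k$.

The curve $Z$ has a model over a finitely generated field $k_0 \subset k$. Fix an
embedding $\iota: k_0 \ra \C$, and let $Z_\iota$ be the resulting complex curve.
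By Lemma \ref{OVERQ}, choose $C_{/\Q}$ with a rational point $O$ and with systole
at least $27 + 8\diam(Z_\iota)$. We claim that
\begin{equation}
\label{CONSTANT} C(K^{\ab}) = C(k).
\end{equation}
Otherwise there would be a Galois cover $Y \ra Z$ over $k$ with abelian group,
and a nonconstant map $Y \ra C$. These data, with the group action, are defined
over a finitely generated extension of $k_0$. Extending $\iota$ to that field, we
contradict Theorem \ref{DIAM}.

Choose $x \in \Q(C)$ with a simple zero at $O$, and regard it as a map to
$\PP^1$. Over $\Q(t)$, consider the fiber product
\[ X_0 = \{ (Q_1, Q_2) \in C \times C \ : \ x(Q_2) = t \, x(Q_1) \}. \]
It has dimension one and is smooth at $(O,O)$. Let $X$ be the normalization of
its irreducible component through this point. Then $X$ is smooth and has a
$\Q(t)$-rational point, so it is geometrically connected.

If $(Q_1,Q_2) \in X_0(K^{\ab})$, then $x(Q_1)$ and $x(Q_2)$ lie in $\PP^1(k)$ by
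(\ref{CONSTANT}). As $t \notin k$, both are $0$ or both are $\infty$. So
$X_0(K^{\ab})$ is finite, hence so is $X(K^{\ab})$, and $K^{\ab}$ is not large.

Finally, a finite extension $K^{\ab}(\alpha)$ lies between $K(\alpha)$ and
$K(\alpha)^{\ab}$. The curve just constructed, for the field $K(\alpha)$, shows
that it is not large either. \qed

\medskip\noindent
Remark: For every sufficiently large $g$ there is a curve of genus $g$ over $\Q$
which is not dominated by an abelian cover of $\PP^1$. To see this we pass to
double covers, a device used in \cite[$\S 3.2$]{Clark} and credited there to
Poonen. Take $C$ from Lemma \ref{OVERQ} with $s = 28$, and $O \in C(\Q)$. For
$m > g(C)$ the divisor $2mO$ is very ample, so some function in $\Q(C)$ has polar
divisor $2mO$ and only simple zeros. Its square root defines a curve of genus
$2g(C) - 1 + m$ which dominates $C$.

\section{Some final remarks}

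\subsection{Finiteness}
There is no Northcott property to turn the bound of Theorem \ref{HEIGHT} into a
finiteness statement, since the degrees of abelian points are unbounded.

\begin{ques}
Suppose $\sys(C) > 27$. Is $C(K^{\ab}) \setminus C(\C)$ finite for every complex
function field $K$ in one variable?
\end{ques}

\subsection{Higher-dimensional targets}
Let $\Omega \subset \C^n$ be a bounded domain. Its Carath\'eodory distance is
$c(u,v) = \sup d(\chi(u), \chi(v))$, where $\chi$ runs over the holomorphic maps
$\Omega \ra \Delta$.

\begin{prop}
Let $\Gamma$ be a torsion-free, properly discontinuous group of automorphisms of
$\Omega$ such that
$\inf \{ c(u, \gamma u) : u \in \Omega, \ 1 \neq \gamma \in \Gamma \} > 27$. Then
Theorem \ref{PLANE} holds with $\Gamma \backslash \Omega$ in place of $C$.
\end{prop}

\begin{pf}
Composing with each $\chi$, Lemma \ref{MIDPOINT} gives
$c(F(y), F(\sigma_a y)) \leq 2r + 6.7$ for maps $F$ to $\Omega$. The proof of
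Proposition \ref{LIFT} now applies, with displacement measured by $c$ and with
``null-homotopic'' read as ``lifting to a loop in $\Omega$.'' Conclude as in
$\S 3.1$, one coordinate at a time.
\end{pf}

\subsection{Solvable covers}
No lower bound on the systole alone can answer Zariski's question. Start with a
curve of genus $2$ and pass repeatedly to the maximal unramified abelian cover of
exponent $2$. The resulting curves are Galois over $\PP^1$, with $2$-groups as
Galois groups. Their systoles tend to infinity, because surface groups are
residually $2$-groups. However, the derived lengths of these Galois groups are
unbounded.

\begin{ques}
Given $n$, is there a constant $s(n)$ such that no curve of systole greater than
$s(n)$ is dominated by a Galois cover of $\PP^1$ whose group is solvable of
derived length at most $n$?
\end{ques}

\noindent We do not know the answer for $n = 2$. Lemma \ref{SCHWARZ} needs one
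automorphism to fix a whole fiber, and Proposition \ref{LIFT} needs commutativity
to be detected on generators. Lin's Liouville theorem likewise fails for solvable
covers \cite{LZ}.

\subsection{Global fields}
Our discs come from an archimedean absolute value on the field of constants.
Number fields and function fields over finite fields offer nothing of the kind,
so the argument does not apply to them.

\section*{Appendix: hyperbolic quotients}

\noindent Points of $C$ with a given Galois group $G \subset S_n$ give rational
points on the variety $C^n/G$. Rawson \cite{Rawson} showed that these varieties
are of general type when $G$ is solvable and $g(C) \geq 5$. A variety of general
type may still contain rational curves. For abelian $G$ and large systole we can
exclude these, and all entire curves as well.

\begin{prop}
Suppose $\sys(C) > 27$. For every $n$ and every abelian subgroup $G$ of $S_n$,
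the projective variety $C^n/G$ is Kobayashi hyperbolic.
\end{prop}

\begin{pf}
By Brody's theorem for compact complex spaces \cite{Brody}, \cite{Lang}, it is
enough to show that every holomorphic map $\C \ra C^n/G$ is constant. The
quotient map $C^n \ra C^n/G$ is finite and open, so its reduced fiber product
with $\C$ is an analytic curve, finite over $\C$. The group $G$ acts on the
normalization, with quotient $\C$. Let $Y$ be a connected component of the
normalization. Its stabilizer, modulo the elements acting trivially on $Y$, makes
$Y$ an abelian cover of $\C$. By Theorem \ref{PLANE} the $n$ projections
$Y \ra C$ are constant, and hence so is the given map.
\end{pf}

\noindent Remark: Lang conjectured \cite{Lang} that a hyperbolic projective
variety over a number field has finitely many rational points. Suppose that $C$
is defined over a number field $E \subset \C$ and that $\sys(C) > 27$. A point
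$P$ for which $E(P)/E$ is abelian with group $G$ gives the $E$-rational point
$(\sigma P)_{\sigma \in G}$ of $C^G/G$. So Lang's conjecture would imply that $C$
has only finitely many $E^{\ab}$-points of each degree.

\end{document}
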